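# The sharp Hölder exponent for uniqueness in three-dimensional hypoviscous elastodynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the Hölder regularity at which uniqueness is lost for 3D incompressible Hookean elastodynamics with viscosity $(-\Delta)^\theta$, $0<\theta<\frac12$. Weak solutions of class $C^\alpha$ are unique if $\alpha>\frac12-\theta$. Below this exponent, an arbitrarily small shear velocity applied to the undeformed material generates infinitely many global solutions, all smooth for $t>0$ and all satisfying the energy equality. The construction is an inverse cascade of parametric resonances. Without viscosity, we prove uniqueness for $\alpha>\frac12$ and conservation of energy for $\alpha>\frac14$.

**Keywords:** Viscoelastic Fluid; Weak Solution; Uniqueness; Parametric Resonance

## 1 Introduction

This paper concerns the incompressible Hookean viscoelastic system on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$:
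$$
\begin{cases}
\partial_tv+v\cdot\nabla v+Dv+\nabla p=\operatorname{div}(FF^T),\\
\partial_tF+v\cdot\nabla F=\nabla v\,F,\\
\operatorname{div}v=0,\quad \operatorname{div}F^T=0.
\end{cases}\tag{1.1}
$$
The unknowns are the velocity $v$, the pressure $p$ and the deformation gradient $F$. We write $D=(-\Delta)^\theta$ for $\theta>0$, and set $D=0$ in the inviscid case $\theta=0$. We study weak solutions in which $F$ really is the gradient of an incompressible motion.

**Definition 1.1.** Let $0<\alpha<1$. A *$C^\alpha$ solution* on $[0,T]$ is a distributional solution $(v,F)\in C^\alpha([0,T]\times\mathbb T^3)$ of (1.1) for which there is a $C^1$ family of diffeomorphisms $X(t,\cdot)$, with $X(t,a)-a$ periodic, such that
$$\partial_tX=v\circ X,\qquad \nabla_aX=F\circ X,\qquad \det\nabla_aX=1 .$$

We first recall what is known. Small smooth solutions are global; see Sideris and Thomases [19] and Lei [14] in the inviscid case, and Lin, Liu and Zhang [16] in the viscous case. Hu and Wu [13] proved weak-strong uniqueness for $\theta=1$. For $\theta=0$ on $\mathbb R^3$, Andersson and Kapitanski [2] obtained local solutions below the classical exponent $H^{5/2}$. H. Zhang [21] found a null structure of wave map type and reached $H^s$, $s>\frac32$, for small data. Z. Zhang and Zhou [22] then treated the critical Besov space.

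On the side of non-uniqueness, Chen and Liu [3] used convex integration to construct weak solutions in $C_tH^\beta$, with $\beta>0$ small, for $0\le\theta<1$. Li, Qu, Zeng and Zhang [15] treated compressible hyperviscous models. These constructions do not give continuous solutions and do not require $F$ to come from a motion. Mao and Qu [17] proved non-uniqueness for elastic systems without the incompressibility constraint, and Giardi and Székelyhidi [10] constructed $C^{1/5-}$ solutions of ideal MHD. To our knowledge, no sharp Hölder threshold for uniqueness was known for (1.1).

Our main result identifies this threshold.

**Theorem 1.2.** *Let $0<\theta<\frac12$. The $C^\alpha$ solutions of (1.1) are determined by their initial data if $\alpha>\frac12-\theta$. They are not if $\alpha<\frac12-\theta$.*

It is a consequence of the next two statements.

**Theorem 1.3.** *Let $0<\theta<\frac12$ and $0<\alpha<\frac12-\theta$. There is a mean-zero shear velocity $v_0=v_0(x_1)\perp e_1$, arbitrarily small in $C^\alpha$, such that the datum $(v_0,\mathrm{Id})$ has a continuum of global solutions. Each is a $C^{\alpha'}$ solution for every $\alpha'<\frac12-\theta$, is smooth for $t>0$, and satisfies*
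$$\|v(t)\|_{L^2}^2+\|F(t)\|_{L^2}^2+2\int_0^t\|D^{1/2}v\|_{L^2}^2=\|v_0\|_{L^2}^2+\|\mathrm{Id}\|_{L^2}^2\qquad(t\ge0).$$

**Theorem 1.4.** *(i) Let $0\le\theta\le\frac12$ and $\alpha>\frac12-\theta$. Two $C^\alpha$ solutions with the same initial data coincide.*

*(ii) If $\theta=0$ and $\alpha>\frac14$, every $C^\alpha$ solution conserves $\|v\|_{L^2}^2+\|F\|_{L^2}^2$.*

*Remark 1.5.* Part (i) needs no smallness, and neither solution has to be Lipschitz. Part (ii) shows that Onsager's exponent $\frac13$, which is the one given by the general theory [7, 11], is not critical for Hookean elastodynamics. We do not settle the endpoint $\alpha=\frac12-\theta$, and we do not prove that the two inviscid exponents are optimal.

The exponent has a simple origin. A standing shear wave of frequency $\lambda$ and strain $z$ solves (1.1) exactly. Because of the null structure, it amplifies transverse waves at the rate $\lambda z^2$ rather than $\lambda z$. It is damped at the rate $\lambda^{2\theta}$, and the two rates balance when $z=\lambda^{\theta-1/2}$.

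We superpose lacunary shear waves that exceed this size by a factor of order $\sqrt{\log\lambda}$. Before it decays, each one amplifies a tiny transverse wave. The averaged stress of the amplified wave then creates the transverse wave needed at the next lower frequency. In this way a perturbation arrives from infinite frequency at $t=0$.

Several ideas come from earlier work:

- Lacunary data, and amplitudes defined by nested square roots so that one scale generates the next, were used for the Navier–Stokes equations by Coiculescu and Palasek [4]. See [8, 12] for related cascades.
- Leaving a known solution through an instability is the approach of Vishik [20] and of Albritton, Brué and Colombo [1].
- Parametric resonance underlies the linear counterexamples of Colombini, Jannelli and Spagnolo [5].
- The proof of Theorem 1.4 uses the Lagrangian wave structure [9, 14, 21], weights of Klainerman–Machedon type [18], and the double regularity of the pressure [6].

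Section 2 states the main iteration and deduces Theorem 1.3. Section 3 analyzes the amplification. Section 4 computes the stress and closes the iteration. Section 5 is independent of these and proves Theorem 1.4.

**Notations:** The torus has total mass one, and $\|\cdot\|$ is the $L^2$ norm or the $L^2$ operator norm. In the Lagrangian variables $(t,a)$ we put
$$\partial=(\partial_t,\nabla_a),\qquad \Box=\partial_t^2-\Delta_a,\qquad Q(g,h)=g_th_t-\nabla_ag\cdot\nabla_ah .$$
The directions $e_2,e_3$ are called horizontal. We write $G\lesssim H$ for $G\le CH$. In Sections 2–4, the constants $C,c>0$ depend only on $\theta$, and $C_j$ depends also on $j$.

## 2 The Cascade Scheme

Let $0<\theta<\frac12$. Since $\operatorname{div}(FF^T)\circ X=\Delta_aX$, smooth solutions are described by
$$\Box X+(Dv+\nabla p)\circ X=0,\qquad v=X_t\circ X^{-1},\qquad\det\nabla_aX=1.\tag{2.1}$$
We use the classical fact that smooth data have a smooth solution, which continues as long as $\|(v,F)\|_{H^3}$ stays bounded.

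We choose large integers $K,L,b$, in this order and depending only on $\theta$, and then a sufficiently large fourth power $\lambda_0$. The constants $C,c$ never depend on $L,b,\lambda_0$. Set
$$\lambda_q=\lambda_0^{b^q},\qquad d_q=\lambda_q^{2\theta},\qquad t_q=\lambda_q^{-K},\qquad\epsilon_q=\lambda_{q+1}^{-2L}.$$
Let $\xi_q=e_2$ for even $q$ and $\xi_q=e_3$ for odd $q$. The transverse waves are
$$W_q=B_q\cos(k_q\cdot a)\,e_1,\qquad k_q=\lambda_q^{1/4}e_1+(\lambda_q+\lfloor d_q\rfloor)\xi_q,$$
where
$$B_0=1,\qquad B_q=\big(1+\tfrac12B_{q-1}\sin(k_{q-1}\cdot a)\big)^{1/2}.\tag{2.2}$$
Induction and the chain rule give $\frac12\le B_q\le\frac32$ and $\|B_q\|_{C^j}\le C_j\lambda_{q-1}^j$.

Their amplification will be governed by the system
$$Z_1'=-\tfrac12Z_1+(Ae^{-s}+1)Z_2,\qquad Z_2'=-\tfrac12Z_2+(Ae^{-s}-1)Z_1,\qquad Z(0)=(0,1).\tag{2.3}$$
Put $I(A)=\int_0^\infty Ae^{-s}(Z_1^2-Z_2^2)\,ds$. By Lemma 2.2 below, for $q\ge1$ we can choose a large $A_q$ with
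$$\epsilon_q^2\,I(A_q)=8\lambda_q\lambda_{q-1}^{-1/4}\epsilon_{q-1},\qquad \lambda_q^{-L}\le\epsilon_qe^{A_q}\le\lambda_q^{1-L}.\tag{2.4}$$
In particular $A_q\le2bL\log\lambda_q$. Define
$$f=\sum_{q\ge1}f_q,\qquad f_q=\frac{z_q}{\omega_q}e^{-d_qt/2}\sin(\omega_qt)\sin(\lambda_qa_1)\,\xi_q,$$
where $z_q=4(A_qd_q/\lambda_q)^{1/2}$ and $\omega_q=(\lambda_q^2-d_q^2/4)^{1/2}$.

Then $\Box f+Df_t=0$. Hence $\bar X=a+f(t,a_1)$ solves (2.1) with zero pressure and with the data
$$F_0=\mathrm{Id},\qquad v_0=\sum_{q\ge1}z_q\sin(\lambda_qx_1)\,\xi_q .$$
For $\alpha<\frac12-\theta$ we have $\|\partial f\|_{C^\alpha_{t,a}}\lesssim\sum z_q\lambda_q^\alpha$, which is finite and tends to zero as $\lambda_0\to\infty$. Also $|\partial^{j+1}f|\le C_jt^{-j/(2\theta)}$.

Let $\Pi$ be the orthogonal projection onto mean-zero fields that are divergence free in the variable $x=\bar X(t,a)$. For $n\ge1$, let $X=\bar X+y$ be the smooth solution of (2.1) that starts at time $t_n$ from
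$$y=0,\qquad y_t=\epsilon_n\Pi W_n .$$
The mean of $y$ remains zero. The inductive estimates at level $q\le n$ state that $X$ exists on $[t_n,t_q]$ and that
$$|\partial y|+|\partial^2y|\le t\quad\text{on }[t_n,t_q]\times\mathbb T^3,\tag{2.5}$$
$$\|\nabla_ay(t_q)\|+\|y_t(t_q)-\epsilon_qW_q\|\le\epsilon_q\lambda_q^{-1/8}.\tag{2.6}$$

They hold for $q=n$. Indeed, the left side of (2.5) is then at most $\lambda_n^C\epsilon_n$. Moreover $\|\Pi W_n-W_n\|\lesssim\lambda_n^{-1/2}$, because $k_n$ is almost orthogonal to $e_1$ and $|\nabla_af(t_n)|\lesssim\lambda_nt_n$.

**Proposition 2.1 (Main Iteration).** *If (2.5) and (2.6) hold at a level $q$ with $1\le q\le n$, then they hold at level $q-1$.*

### 2.1 Proof of Theorem 1.3

By Proposition 2.1, the solution started at $t_n$ exists on $[t_n,t_0]$. It satisfies the bounds (2.8) below uniformly in $n$. A subsequence therefore converges in $C^\infty_{\rm loc}((0,t_0]\times\mathbb T^3)$ to a solution $X=\bar X+y$.

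By (2.5), $y$ extends to a $C^2$ function with $y=y_t=0$ at $t=0$. So $X$ defines a $C^{\alpha'}$ solution with datum $(v_0,\mathrm{Id})$ for all $\alpha'<\frac12-\theta$.

By (2.6), (2.8), the decay of $f$ and interpolation, $(v,F-\mathrm{Id})(t_0)$ is small in $H^3$. Inequality (2.7) with $N=3$ then shows that the solution is global. The energy equality holds between positive times, and it extends to $t=0$ by continuity.

Finally, (2.6) with $q=0$ shows that the Fourier coefficient of $\partial_tX_1(t_0)$ at $k_0$ is nonzero. Hence the translates
$$X(t,a+se_2)-se_2,\qquad 0\le s<2\pi/(k_0\cdot e_2),$$
are distinct, while their initial data agree. They give distinct pairs $(v,F)$, since $F$ determines $X$ once $X-a$ has mean zero. ∎

### 2.2 Auxiliary Lemmas

**Lemma 2.2.** *We have $|Z(s)|\le\exp(A(1-e^{-s})-s/2)$. The function $I$ is continuous, and $A^{-3}e^{2A}\lesssim I(A)\le e^{2A}$ for large $A$.*

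*Proof.* The first bound follows from $(|Z|^2)'=-|Z|^2+4Ae^{-s}Z_1Z_2$, and it implies continuity. With $V=Ae^{-s}(Z_1^2-Z_2^2)$ one computes $(V-|Z|^2)'=|Z|^2-2V$. Hence
$$2I(A)=\int_0^\infty|Z|^2ds-A-1,$$
which gives the upper bound.

For $s\le\log A$ the off-diagonal coefficients in (2.3) are nonnegative. So $Z_1,Z_2\ge0$ there, and $(Z_1+Z_2)'\ge(Ae^{-s}-\frac32)(Z_1+Z_2)$. Thus $Z_1+Z_2\ge A^{-3/2}e^{A-e}$ on $[\log A-1,\log A]$, which gives the lower bound. ∎

**Lemma 2.3.** *Let $U=(v,F-\mathrm{Id})$ come from a smooth solution of (2.1) and have mean zero. If $\|U\|_{L^\infty}\le c$, then for every $N\ge3$ there is a quantity $\mathcal E_N$ comparable to $\|U\|_{H^N}^2$ such that*
$$\mathcal E_N'+c\|U\|^2_{\dot H^{N+\theta}}\le C_N\|\nabla U\|_{L^\infty}\mathcal E_N.\tag{2.7}$$
*Consequently, as long as the bound in (2.5) holds,*
$$|\partial^jX|+|\partial^jy|\le C_jt^{-C_j}\qquad(j\ge1).\tag{2.8}$$

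*Proof.* Let $G=F-\mathrm{Id}$, and denote columns by superscripts. The vector fields $F^j$ commute. So a derivative $U_N=(V,H)$ of $U$ of order $N$ satisfies
$$\begin{aligned}
\partial_tV+v\cdot\nabla V+DV+\nabla p_N&=F^k\cdot\nabla H^k+r,\\
\partial_tH^k+v\cdot\nabla H^k&=F^k\cdot\nabla V+r,\\
\partial_kH^j-\partial_jH^k&=G^j\cdot\nabla H^k-G^k\cdot\nabla H^j+r.
\end{aligned}$$
Here each $r$ obeys Moser's estimate $\|r\|\le C_N\|\nabla U\|_{L^\infty}\|U\|_{H^N}$. Up to terms bounded by the right side of (2.7), we have $\frac{d}{dt}\|U_N\|^2=-2\|V\|_{\dot H^\theta}^2$.

Now use the cross term $\mathcal C=-\langle|\nabla|^{2\theta-2}\operatorname{div}H,V\rangle$. The pressure does not contribute to $\mathcal C'$, because $\operatorname{div}\operatorname{div}H=0$. All the quadratic transport terms have the form $\operatorname{div}(U\otimes U_N)$, and
$$\|U\otimes U_N\|_{H^\theta}\lesssim\|U\|_{L^\infty}\|U_N\|_{H^\theta}+\|\nabla U\|_{L^\infty}^{1/2}\|U_N\|.$$
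The third equation controls the curl of $H$ in the same way. Up to admissible terms we obtain
$$\mathcal C'\le-c\|H\|^2_{\dot H^\theta}+C\|V\|^2_{\dot H^\theta},$$
with $c,C$ independent of $N$. Adding a small multiple of $\mathcal C$ to $\|U_N\|^2$ and summing over the derivatives gives (2.7).

Under (2.5), $U$ is small and $\|\nabla U\|_{L^\infty}\lesssim t^{-1/(2\theta)}$. By interpolation, the dissipation in (2.7) controls $\mathcal E_N^{1+\theta/N}$. So $C_Nt^{-C_N}$ is a supersolution for large $C_N$, and it dominates $\mathcal E_N$ at $t_n$. Time derivatives are bounded using the equation. ∎

## 3 The Perturbation

We now fix $q$. Exchanging $e_2$ and $e_3$ if necessary, we assume $\xi_q=e_2$. We drop the index from $\lambda_q,d_q,z_q,A_q,B_q,W_q$ and put
$$\mu=\lambda_{q-1},\qquad\gamma(t)=dAe^{-dt}=\tfrac1{16}\lambda z^2e^{-dt},\qquad\Gamma(t)=\int_0^t\gamma,\qquad t_*=\frac{\log^2\lambda}{d}.$$
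Then $\Gamma\le A$ and $t_q<t_*<t_{q-1}/2$.

We write $G\lessapprox H$ for $G\le\mu^CH$. This absorbs powers of $A$ and of $\log\lambda$. Since $b$ is large, $\mu^C\lambda^{-c}\le\lambda^{-c/2}$. We shall decrease $c$ finitely many times.

A prime on $f$ denotes $\partial_{a_1}$. On $[t_q,t_{q-1}]$ the waves $f_l$ with $l>q$ have already decayed. So $f_\circ=f-f_q$ satisfies
$$\|f_\circ'\|_{C^j}\lesssim t\mu^{j+1},\qquad|\partial^{j+1}f_\circ|\lesssim\mu^j\qquad(0\le j\le20).\tag{3.1}$$
For $t\ge t_*$, the same bounds hold for $f$ itself.

### 3.1 The Linearized System

We identify functions of $a$ with functions of $x=\bar X(t,a)$, and use the following conventions.

- The operators $\nabla,\operatorname{div},D,\Pi$ act in $x$. Thus $\nabla=\nabla_a-e_1(f'\cdot\nabla_a)$.
- The counterparts of $D,\Pi$ in the variable $a$ are $D_a,\mathbb P$. In the variable $a+f_\circ$ they are $D_\circ,\Pi_\circ$.
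- Time derivatives are taken at fixed $a$, and $\perp$ denotes the complementary projection.

Horizontal derivatives commute with all these operators. We may therefore fix a horizontal frequency $k_h$, and we write $m=|k_h|$.

We shall see in Section 3.4 that the linearization of (2.1) is
$$\Pi\mathcal Ly=0,\quad\operatorname{div}y=0,\qquad\mathcal Ly=\Box y-\partial_{x_j}(y_j\Box f)+D\big(y_t-\partial_{x_j}(y_jf_t)\big).\tag{3.2}$$
If $\operatorname{div}y=0$, then $\mathcal Ly=\Box y+Dy_t+Ey$, where $Ey=y_1Df_t'-D(y_1f_t')$.

Apply $\partial_t$ and $\Box$ to the identity $\operatorname{div}_a(y-f'y_1)=0$. This gives $\operatorname{div}(y_t-f_t'y_1)=0$ and then $\operatorname{div}\mathcal Ly=2\operatorname{div}Q(f',y_1)$. So (3.2) becomes
$$\Box y+Dy_t+Ey=2\Pi^\perp Q(f',y_1).\tag{3.3}$$
Conversely, (3.3) implies $(\Box+D\partial_t)\operatorname{div}y=0$, so it propagates the constraint.

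For $m=0$ we have $y_1=0$, and (3.3) is the damped wave equation $\Box y+D_ay_t=0$. All the estimates below are then immediate, so we assume $m\ge1$ in their proofs.

The elementary bound $\big||n+k|^{2\theta}-|n|^{2\theta}\big|\lesssim|k||n|^{2\theta-1}$ gives
$$\|Ey\|\lesssim(\mu+dz)\|\partial y\|.\tag{3.4}$$

At fixed $k_h$, the operators $\mathbb P$ and $D_a$ are convolutions in $a_1$. Away from $h=0$ their kernels are bounded by $Cme^{-m|h|}$ and $C|h|^{-1-2\theta}e^{-m|h|/2}$. The kernels of $\Pi$ and $D$ are obtained by inserting the factor
$$\exp\big(ik_h\cdot(f(t,a_1)-f(t,a_1-h))\big),\tag{3.5}$$
and likewise for $f_\circ$. Put $\varepsilon=z+\mu t_*\le\lambda^{-c}$. On $[t_q,t_*]$, Schur's test gives
$$\begin{gathered}
\|\Pi-\mathbb P\|+\|\Pi_\circ-\mathbb P\|\lesssim\varepsilon,\qquad\|D-D_a\|+\|D_\circ-D_a\|\lesssim\varepsilon m^{2\theta},\\
\|[\partial,\Pi_\circ]\|\lesssim\mu,\qquad\|[\Box,\Pi_\circ]y\|\lesssim\mu^2\|\partial y\|.
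\end{gathered}\tag{3.6}$$

The right side of (3.3) has size $\lambda z$. The next lemma reduces it to $\lambda z^2$. Let $\Theta=\sin\lambda t\cos\lambda a_1$, let $R$ be the multiplier with symbol $k_2^2/|k|^2$ in $a$, and put
$$\mathcal Mw=-32\gamma\lambda^{-1}\,\mathbb P\big[e_1\,\Theta\,R\,Q(\Theta,(\mathbb Pw)_1)\big].$$
We have $|\mathbb P(k)e_1|=m/|k|$ and $R(n)\le m^2/|n|^2$. If $|k-n|=\lambda$, one of $|k|,|n|$ is at least $\lambda/2$. Hence
$$\|\mathcal Mw\|\lesssim\gamma\min(1,m/\lambda)\,\|\partial(\mathbb Pw)_1\|.\tag{3.7}$$

**Lemma 3.1.** *Let $y$ solve (3.2) on $[t_q,t_*]$, and write $y=w+\eta$ with $w=\Pi_\circ y$. Then $\eta=\Pi_\circ^\perp(f_q'y_1)$ and $\|\partial\eta\|\lessapprox z\|\partial y\|$. Moreover,*
$$\Box w+D_aw_t=\mathcal Mw+r,\qquad\|r\|\le\lambda^{-c}(d+m^{2\theta})\|\partial w\|.\tag{3.8}$$

*Proof.* The field $y-f_q'y_1$ is divergence free in the variable $a+f_\circ$, which gives the formula for $\eta$.

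The only term of $\partial\eta$ that needs comment is $\Pi_\circ^\perp(y_1\partial f_q')$. With $\partial_1$ taken in the variable $a+f_\circ$, write
$$y_1\partial f_q'=\partial_1(y_1\partial f_q)-(\partial_1y_1)\,\partial f_q,$$
and use $\Pi^\perp_\circ(e_2\partial_1g)=\Pi_\circ^\perp(e_1\partial_2g)$. This bounds the term by $Cz\|\partial y\|$. In particular $\|\partial w\|$ and $\|\partial y\|$ are comparable.

Since $\Pi^\perp g$ is a gradient in $x$, we have $\Pi_\circ\Pi^\perp g=-\Pi_\circ(e_1\,f_q'\cdot\Pi^\perp g)$. Applying $\Pi_\circ$ to (3.3) therefore gives
$$\Box w+\Pi_\circ Dy_t=-2\Pi_\circ\big[e_1\,f_q'\cdot\Pi^\perp Q(f',y_1)\big]+[\Box,\Pi_\circ]y-\Pi_\circ Ey .$$
By (3.4), (3.6) and $[D_\circ,\Pi_\circ]=0$, the last two terms and $\Pi_\circ Dy_t-D_aw_t$ can be put into $r$.

In the remaining term we make the following replacements. The errors are listed as multiples of $\|\partial w\|$, up to a factor $\mu^C$.

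1. Replace $f'$ by $f_q'$, with error $z$.
2. Replace both projections by the flat ones, and $y_1$ by $w_1$, with error $d\varepsilon$.
3. Replace $(f_q',\partial f_q')$ by $ze^{-dt/2}(\Theta,\partial\Theta)e_2$, with error $d^2/\lambda$.
4. Replace $w_1$ by $(\mathbb Pw)_1$. By (3.6), $\|\partial\mathbb P^\perp w\|\lesssim(\varepsilon+\mu/m)\|\partial w\|$. By the proof of (3.7), the error is $d(\varepsilon+\lambda^{-1})$.

The result is $\mathcal Mw$. ∎

### 3.2 Growth and Decay

The iteration needs the exact constant in the growth rate.

**Lemma 3.2.** *Let $w$ satisfy (3.8), and let $t_q\le t'\le t\le t_*$. Then*
$$\|\partial w(t)\|\lesssim e^{C(\Gamma(t)-\Gamma(t'))-m^{2\theta}(t-t')/4}\|\partial w(t')\|,\tag{3.9}$$
$$\|\partial w(t)\|\lesssim e^{\beta_m(\Gamma(t)-\Gamma(t'))}\|\partial w(t')\|,\tag{3.10}$$
*where $\beta_m=1$ for $\lambda/2\le m\le2\lambda$ and $\beta_m=\frac14$ otherwise.*

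*Proof.* On the mode $k$, the propagator of $\Box+D_a\partial_t$ has energy norm at most $Ce^{-|k|^{2\theta}t/2}$. Duhamel's formula, (3.7) and Gronwall's inequality give (3.9).

This implies (3.10) when $m^{2\theta}\ge4CdA$. We may thus assume $m\lessapprox\lambda$. Call a term *negligible* if it is $O(\lambda^{-c}d\|\partial w\|^2)$. Such terms are harmless, because $\lambda^{-c}dt_*\le1$. Up to negligible terms,
$$\tfrac12\tfrac{d}{dt}\|\partial w\|^2\le\langle\mathcal Mw,w_t\rangle .$$
Let $\delta=(1-2\theta)/10$. By (3.7) we may also assume $m\ge\lambda^{1-\delta}$.

Put $g=(\mathbb Pw)_1$. For $\zeta=(\omega,k)$ with $\omega=\pm|k|$, set $c_\zeta=\frac12(\partial_t+i\omega)\hat g(k)$. Then
$$2\sum|c_\zeta|^2=\|\partial g\|^2,\qquad c_\zeta'=i\omega c_\zeta+\tfrac12\widehat{\Box g}(k).$$
Insert $\Theta=\frac1{4i}\sum_{\tau,\sigma=\pm1}\tau e^{i\lambda(\tau t+\sigma a_1)}$ and symmetrize. We obtain
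$$\langle\mathcal Mw,w_t\rangle=-i\gamma\sum\tau\tau'R(n)(p-p')\,c_\zeta\overline{c_{\zeta'}}\,e^{i\lambda(\tau-\tau')t},\qquad p=\tau-\frac{\sigma k_1}{\omega}.$$
The sum runs over triples $(\zeta,\tau,\sigma)$ and $(\zeta',\tau',\sigma')$ with $n=k+\sigma\lambda e_1=k'+\sigma'\lambda e_1$. Each $\zeta$ occurs boundedly often.

The terms with $|k|$ or $|k'|$ above $\lambda^{1+\delta}$ are negligible, because $R(n)$ is small. For the others, put $\Omega=\omega-\omega'+\lambda(\tau-\tau')$.

Consider first the terms with $|\Omega|\ge\lambda^{1-5\delta}$. Dividing each by $i\Omega$ gives a quadratic form of size $O(\lambda^{-c}\|\partial w\|^2)$. On these frequencies $\|\Box g\|\lessapprox\lambda^{2\theta+\delta}\|\partial w\|$. So the time derivative of this form equals the sum of these terms, up to a negligible error. We subtract the form from the energy.

For $|\Omega|<\lambda^{1-5\delta}$ there are four cases.

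- *$\tau=\tau'$, $\sigma=\sigma'$.* Then $\zeta=\zeta'$ and $p=p'$.
- *$\tau=\tau'$, $\sigma\ne\sigma'$.* Here $2\lambda|k_1+k_1'|=|\omega^2-\omega'^2|$. Hence $|p-p'|=|k_1/\omega+k_1'/\omega'|\lesssim\lambda^{-4\delta}$, and these terms are negligible.
- *$\tau\ne\tau'$, $\sigma\ne\sigma'$.* This case does not occur, because $k-k'=\pm2\lambda e_1$ and
$$|(\omega-\omega')^2-4\lambda^2|=2|\omega\omega'-k\cdot k'|\ge\frac{|k\times k'|^2}{|k||k'|}\ge4\lambda^{2-4\delta}.$$
- *$\tau\ne\tau'$, $\sigma=\sigma'$.* Then $k=k'$ and $\omega=-\omega'=-\tau\lambda+O(\lambda^{1-5\delta})$. So $p-p'=\tau|n|^2/\lambda^2+O(\lambda^{-5\delta})$. Since $m\le|k|$, it follows that $R(n)|p-p'|\le\beta_m+O(\lambda^{-5\delta})$.

In the last case each $k$ contributes four terms. Up to negligible errors, their total is at most
$$4\gamma\beta_m\sum_k|c_{(|k|,k)}||c_{(-|k|,k)}|\le\gamma\beta_m\|\partial w\|^2.$$
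Gronwall's inequality for the modified energy gives (3.10). ∎

**Lemma 3.3.** *For $t_*\le t'<t\le t_{q-1}$, solutions of (3.3), constrained or not, satisfy*
$$\|\partial y(t)\|\lesssim e^{-m^{2\theta}(t-t')/4}\|\partial y(t')\|,\qquad\|\partial y(t)\|\lesssim(t-t')^{-C}\|\partial y(t')\|_{H^{-10}}.$$
*The solution with data $(0,G)$ at $t_*$ differs from $(0,G)$ by $O(\mu^{-4}\|G\|_{H^2})$ in the energy norm. For $m=0$, (3.3) is understood as the damped wave equation.*

*Proof.* Write (3.3) as $\Box y+D_ay_t=\mathcal Ry$. By (3.1) and the kernel formula (3.5), there is an absolute integer $C_0$ such that
$$\|\mathcal Ry\|_{H^j}\lesssim\mu^{C_0}(1+tm^{2\theta})\|\partial y\|_{H^j},\qquad|j|\le10.$$
We fix $K=C_0+4$, so that $\mu^{C_0}t_{q-1}=\mu^{-4}$. Duhamel's formula and Gronwall's inequality then give the first estimate, in each of these spaces $H^j$.

The damped wave propagator gains $\theta$ derivatives with norm at most $Ct^{-1/2}e^{-m^{2\theta}t/4}$. By Duhamel's formula, the full propagator gains $\theta$ derivatives with norm at most $C(t-t')^{-1/2}$. Iterating on subintervals gives the second estimate.

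For the last claim, note that $(t-t_*)G$ solves the equation up to an error $O(\mu^{C_0}\|G\|_{H^2})$. ∎

### 3.3 The Principal Part of the Perturbation

Define
$$Y(t)=\lambda^{-1}\big(Z_1(dt)\cos\lambda t+Z_2(dt)\sin\lambda t\big).$$
By Lemma 2.2, $\lambda|Y|+|Y'|\lesssim e^\Gamma$. Let $P$ be the projection onto the band $\lambda/2\le m\le2\lambda$.

**Lemma 3.4.** *Let $y^p=Py^p$ solve (3.2), with $\|\nabla_ay^p\|+\|y^p_t-W\|\lesssim\lambda^{-1/8}$ at time $t_q$. Then $w=\Pi_\circ y^p$ satisfies*
$$\|\partial(w-YW)\|+\lambda\|w-YW\|\le\lambda^{-c}e^A\quad\text{on }[t_q,t_*].$$

*Proof.* Put $\vartheta=k_q\cdot a$. The envelope $B$ varies at frequency $\mu$. So a homogeneous multiplier acting on $Be^{i(\pm\vartheta+l\lambda a_1)}$, with $l$ bounded, can be replaced by its value at $\lambda(le_1\pm e_2)$, with relative error $\lambda^{-c}$. In particular $R$ becomes $\frac12$, and
$$\mathcal M(YW)=-4\gamma\sin(2\lambda t)\,Y'\,\big(W+\mathbb P(W\cos2\lambda a_1)\big)+O(\lambda^{-c}de^\Gamma).\tag{3.11}$$
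We also have
$$D_aW=dW+O(\lambda^{-c}d),\qquad-\Delta_aW=(\lambda^2+2\lambda d)W+O(\lambda^{1-c}d).$$
Thus the coefficient of $W$ in $(\Box+D_a\partial_t-\mathcal M)(YW)$ is
$$Y''+dY'+(\lambda^2+2\lambda d)Y+4\gamma\sin(2\lambda t)Y'.$$
Up to $O(\lambda^{-c}de^\Gamma)$, its coefficients of $\cos\lambda t$ and $\sin\lambda t$ are
$$2dZ_2'+dZ_2+2dZ_1-2\gamma Z_1\qquad\text{and}\qquad-2dZ_1'-dZ_1+2dZ_2+2\gamma Z_2 .$$
Both vanish by (2.3).

The remaining terms have the form $\gamma Z_i(dt)e^{il\lambda t}G(a)$, where $-\Delta_aG=n\lambda^2G+O(\lambda^{2-c})$, with $n\in\{1,5\}$, $l^2\in\{1,9\}$ and $n\ne l^2$. We divide each by $(n-l^2)\lambda^2$ and subtract it from $YW$. These correctors have energy norm $O(\gamma e^\Gamma/\lambda)$.

The corrected field solves $\Box w+D_aw_t=\mathcal Mw$ up to $O(\lambda^{-c}de^\Gamma)$. So does $\Pi_\circ y^p$, by Lemmas 3.1 and 3.2. Their data at $t_q$ differ by $O(\lambda^{-c})$. Apply $P$, which changes $W$ by $O(\lambda^{-c})$ in $L^2$ and by $O(\lambda^{1-c})$ in $H^1$. The claim follows from Duhamel's formula and (3.10) with $r=0$. ∎

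### 3.4 Verification of Inductive Estimates for the Perturbation

Now $y=X-\bar X$ is again the nonlinear perturbation. As long as the bound in (2.5) holds and $t_q\le t\le t_{q-1}$, we have
$$N(y):=\sum_{j\le2}\|\partial_t^jy\|_{C^6}\le\lambda^C\|\partial y\|^{9/10}.\tag{3.12}$$
For $j\le1$ this is interpolation with (2.8). For $j=2$, subtracting the equations for $X$ and $\bar X$ gives $\|y_{tt}\|_{C^6}\le\lambda^C\|\partial y\|_{C^9}$, and we interpolate again.

Let $T$ be the push-forward of densities by the volume-preserving map $x\mapsto x+y$. Equation (2.1) reads $\Pi(T\Box X+DTX_t)=0$. Taylor's formula gives
$$Tg=g-\partial_{x_j}(y_jg)+\tfrac12\partial_{x_i}\partial_{x_j}(y_iy_jg)+\text{a cubic remainder}.$$
The constraint $\det(\mathrm{Id}+\nabla y)=1$ reads
$$\operatorname{div}y=\tfrac12\operatorname{div}(y\cdot\nabla y-y\operatorname{div}y)-\det\nabla y.$$
Hence, with $u=\Pi y$, we have $y=u+\frac12\Pi^\perp(u\cdot\nabla u)$ up to cubic terms. It follows that
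$$\Pi\mathcal Lu=-\Pi\mathcal N(u)-\tfrac12\Pi\mathcal L\,\Pi^\perp(u\cdot\nabla u)+O_{L^2}\big(\lambda^CN(y)^3\big),\tag{3.13}$$
where $\mathcal N$ is defined by
$$\int\phi\cdot\mathcal N(u)=\int(u\cdot\nabla\phi)\cdot\Box u+(u\cdot\nabla D\phi)\cdot u_t+\tfrac12u_iu_j\big(\partial_{x_ix_j}\phi\cdot\Box f+\partial_{x_ix_j}D\phi\cdot f_t\big).\tag{3.14}$$
Both $\partial(y-u)$ and the right side of (3.13) are $O(\lambda^CN(y)^2)$ in $L^2$.

Put $s_*=\epsilon_qe^A$, so that $\lambda^{-L}\le s_*\le\lambda^{1-L}$. Suppose that the bound in (2.5) and the bound $\|\partial y\|\le\lambda\epsilon_qe^{\Gamma}$ hold on an initial part of $[t_q,t_{q-1}]$. Then the source in (3.13) is at most $\lambda^C(\epsilon_qe^\Gamma)^{9/5}$.

By Lemmas 3.1–3.3, the linear propagator has norm at most $Ce^{\Gamma(t)-\Gamma(t')}$. For $L$ large, we therefore get
$$\|\partial y\|\lesssim\epsilon_qe^\Gamma,\qquad N(y)\le\lambda^Cs_*^{9/10}\ll t_q.$$
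This improves both assumptions. So $X$ exists up to $t_{q-1}$, and (2.5) holds at level $q-1$.

Let $\epsilon_qy^p$ be the solution of (3.2) with data $P(u,u_t)(t_q)$. By (2.6), Lemma 3.4 applies to $y^p$. By (3.10), the rest of the data grows at most to $C\epsilon_qe^{A/4}\le s_*^2$. Thus
$$\|\partial(u-\epsilon_qy^p)\|\le s_*^{3/2}\quad\text{on }[t_q,t_{q-1}].\tag{3.15}$$
Since $dt_*=\log^2\lambda\gg A$, (3.9) gives $\|\partial y^p(t_*)\|\le1$. Consequently
$$\|\partial y\|\lesssim s_*^{3/2},\qquad\lambda^CN(y)^2\le s_*^{5/2}\quad\text{on }[t_*,t_{q-1}].\tag{3.16}$$

## 4 The Estimate of the Stress

It remains to prove (2.6) at level $q-1$. We show that the amplified wave leaves behind the velocity
$$G=-\kappa\,\mathbb P(e_3\,\partial_3B^2),\qquad\kappa=\frac{\epsilon_q^2I(A)}{4\lambda}=2\mu^{-1/4}\epsilon_{q-1}.$$
Since $\kappa\ge\lambda^{-3}s_*^2$ and $L$ is large, errors of size $\lambda^Cs_*^{5/2}$ are $O(\kappa/\lambda)$.

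### 4.1 Test Functions

We test (3.13) against solutions of the adjoint equation, whose operator is
$$\mathcal L^*\phi=\Box\phi-\partial_tD\phi+(\nabla\phi)^T\Box f+(\nabla D\phi)^Tf_t .$$
A dot denotes the time derivative at fixed $x$. Using Fourier series in $x$, put
$$|g|_j=\sum_k\langle k\rangle^j|\hat g(k)|,\qquad[\phi]_j=|\dot\phi|_j+|\nabla\phi|_j,\qquad\nu_j=1+z\lambda^j,\qquad\Lambda=\mu^{K/\theta}.$$

Let $\phi^0(t,x)=\Pi\phi^0$ be smooth and affine in $t$, with horizontal frequencies $m\le\Lambda$. Normalize it by $|\phi^0(t_*)|_6+|\dot\phi^0|_6\le1$. Let $S$ be the symmetric part of $\nabla\phi^0$.

**Lemma 4.1.** *Let $\phi=\Pi\phi$ solve $\Pi\mathcal L^*\phi=0$ on $[t_q,t_*]$, with the same Cauchy data as $\phi^0$ at $t_*$. Then*
$$\phi=\phi^0+\psi+\rho,\qquad\psi=-\Pi(Sf_q),\qquad[\rho]_j\le\lambda^{-c}\nu_j\quad(0\le j\le2).$$
*Moreover $[\phi]_j\lesssim\nu_j$ and $\|\mathcal L^*\phi\|_{L^\infty}\lessapprox1+dz$.*

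*Proof.* By the chain rule, $\mathcal L^*=\mathcal L_0+\mathcal J$, where $\mathcal L_0\phi=\ddot\phi-\Delta_x\phi-D\dot\phi$ and
$$\begin{aligned}
\mathcal J\phi={}&-(\nabla\phi+\nabla\phi^T)Df_t+(\nabla D\phi)^Tf_t-f_t\cdot\nabla D\phi\\
&+2f_t\cdot\nabla\dot\phi-2f'\cdot\nabla\partial_{x_1}\phi+(f_t\otimes f_t-f'\otimes f'):\nabla^2\phi .
\end{aligned}$$
Each of the last four terms contains a horizontal derivative, which costs only $\Lambda$.

Modulo a gradient, the second term equals $-(\nabla f_t)^TD\phi$. So after applying $\Pi$, its symbol on the frequencies $k$ of $\phi$ and $n$ of $f_t$ is at most $\min(|k|,|n|)|k|^{2\theta}\le|k||n|^{2\theta}$. Hence
$$|\Pi\mathcal J\phi|_j\lessapprox(1+dz)[\phi]_j+(1+dz\lambda^j)[\phi]_0.\tag{4.1}$$
The operator $\mathcal L_0$ is dissipative backward in time on each Fourier mode. So $\phi$ exists and is smooth.

Since $\mathcal L_0f_q=-2D\partial_tf_q$, we have in the norm $|\cdot|_j$
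$$\mathcal L_0\psi=2\Pi(SD\partial_tf_q)+O(z\lambda^j),\qquad\Pi\mathcal J\phi^0=-2\Pi(SD\partial_tf_q)+O(\mu^C\nu_j).$$
The two leading terms cancel. Using also $[\psi]_j\lesssim z\lambda^j$ and (4.1), we find
$$|\Pi\mathcal L^*(\phi^0+\psi)|_j\lessapprox(1+dz)\nu_j.$$

The data of $\rho$ at $t_*$ are those of $-\psi$, and they are $O(\lambda^{-10})$. Furthermore, $t_*(1+dz)\le\lambda^{-c}$ and $t_*(1+dz\lambda^j)\lessapprox\nu_j$. Duhamel's formula and (4.1) now give the bound for $\rho$, first for $j=0$ and then for $j\le2$.

The last assertion follows from $\mathcal L^*\phi=\Pi^\perp\mathcal J\phi$ and $\nu_{2\theta}=1+dz$. ∎

### 4.2 Decomposition of the Stress

We have the identity
$$\frac{d}{dt}\int(\phi\cdot u_t-\phi_t\cdot u+D\phi\cdot u)=\int\phi\cdot\mathcal Lu .$$
Insert (3.13) and integrate over $[t_q,t_*]$. In the second quadratic term, move $\mathcal L$ onto $\phi$. By (2.6) and (3.16), the new boundary terms, the term at $t_q$ and the cubic remainder are all $O(\lambda^Cs_*^{5/2})$.

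Next, $\Box u$ is given by (3.3) up to the source in (3.13). So by (3.15), replacing $u$ with $\epsilon_qy^p$ in the quadratic terms also costs $O(\lambda^Cs_*^{5/2})$.

We have $\|\partial y^p\|+\lambda\|y^p\|\lesssim e^A$. Call a quantity *small* if it is $O(\lambda^{-1-c}e^{2A})$.

Consider $\int\mathcal L^*\phi\cdot(y^p\cdot\nabla y^p)$ and all the terms of (3.14) except the first. By Lemma 4.1, each is $\lessapprox(1+dz)\lambda^{-1}e^{2A}$. Their time integrals are therefore small. We are left with
$$\int(\phi\cdot u_t-\phi_t\cdot u+D\phi\cdot u)\Big|_{t=t_*}=-\epsilon_q^2\,\mathcal T[\nabla\phi]+O(\lambda^{-c}\kappa),\tag{4.2}$$
where $(\nabla\phi)_{ij}=\partial_{x_j}\phi_i$ and
$$\mathcal T[\chi]=\int_{t_q}^{t_*}\!\!\int\chi_{ij}\,y^p_j\,\Box y^p_i .$$

### 4.3 The Oscillation Term

**Lemma 4.2.** *Up to a small error, $\displaystyle\mathcal T[\nabla\phi]=-\frac{I(A)}{4\lambda}\int B^2S_{33}(t_*)$.*

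*Proof.* Write $y^p=w+\eta$ as in Lemma 3.1. Then $\|\partial\eta\|+\lambda\|\eta\|\lessapprox ze^A$. Note also that $z^2t_*\lessapprox\lambda^{-1}$.

First take $\chi=\nabla(\phi^0+\rho)$, for which $\|\partial\chi\|_{L^\infty}\le\lambda^{1-c}z$. Integration by parts turns $w_j\Box\eta_i$ into $\eta_i\Box w_j$, and $\eta_j\Box\eta_i$ into $-Q(\eta_i,\eta_j)$. The boundary terms and the terms containing $\partial\chi$ are small.

The terms $\chi\,\eta\,\Box w$ are small by (3.8). Here and below, a factor $D_a$ or $D$ is moved off the velocity, and we use $\|D_ag\|\lesssim d(\|g\|+\lambda^{-1}\|\nabla_ag\|)$. Up to small errors,
$$\mathcal T[\chi]=\iint\chi_{ij}\big[w_j(\mathcal Mw-D_aw_t)_i-Q(\eta_i,\eta_j)\big].\tag{4.3}$$

The right side is $\lessapprox\lambda^{-1}e^{2A}(\|\chi\|_{L^\infty}+\lambda^{-1}\|\partial\chi\|_{L^\infty})$. We may therefore replace $\chi$ by $\nabla\phi^0(t_*,a)$, and we may ignore relative errors $\lambda^{-c}$ in $w$ and $\partial\eta$. From now on $S$ is evaluated at $(t_*,a)$. Put
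$$h=ze^{-dt/2}\sin\lambda t,\qquad J=hh'YY',\qquad\mathbf n=\tfrac12(\cos\lambda a_1\cos\vartheta\,e_2-\sin\lambda a_1\sin\vartheta\,e_1).$$
By Lemma 3.4 and its proof, we may substitute
$$w=YW,\qquad\eta=hYB\mathbf n,\qquad\Pi^\perp Q(f',y^p_1)=h'Y'B\mathbf n .$$

The integrands are now slowly varying functions times trigonometric polynomials in $(\lambda t,\lambda a_1,\vartheta)$. One integration by parts shows that only the averages over these phases matter. There are four contributions.

- By (3.11) and $hh'=8\gamma\sin2\lambda t+O(dz^2)$, the term with $\mathcal Mw$ contributes $-\frac14JB^2S_{11}$.
- The term with $D_aw_t$ contains $YY'$, whose average is zero.
- The average of $\mathbf n\otimes\mathbf n$ is $\frac1{16}(e_1\otimes e_1+e_2\otimes e_2)$. The function $2\lambda^2(hY)^2-((hY)')^2$ has the same average as $2J$. So the term with $Q$ contributes $\frac18JB^2(S_{11}+S_{22})$.
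- Up to $O(z/\lambda)$, $\nabla\psi=-h\cos(\lambda a_1)(S_{22}e_2+S_{32}e_3)\otimes e_1$. In $\mathcal T[\nabla\psi]$ we express $\Box y^p$ by (3.3). The terms with $Dy^p_t$ and $Ey^p$ are small, and the term $2h'Y'B\mathbf n$ contributes $-\frac14JB^2S_{22}$.

Since $\operatorname{tr}S=0$, the sum is $\frac18JB^2S_{33}$. Finally, the average of $J$ is $2\gamma\lambda^{-1}(Z_2^2-Z_1^2)$. Its time integral is $-2I(A)/\lambda$, up to a small error. ∎

### 4.4 Verification of the Inductive Estimate for the New Wave

Combine (4.2) with Lemma 4.2, and restrict to $m\le\Lambda$. At time $t_*$, the Sobolev norms of order at most $10$ in $x$ and in $a$ are comparable by (3.1).

Test functions with $\phi^0(t_*)=0$ give $\|u(t_*)\|_{H^{-8}}\lesssim\lambda^{-c}\kappa$. Those with $\dot\phi^0=0$ then determine $\Pi u_t$, and $\Pi^\perp u_t=\Pi^\perp(f_t'u_1)$. Hence, on the frequencies $m\le\Lambda$,
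$$\|\nabla_au(t_*)\|_{H^{-10}}+\|u_t(t_*)-G\|_{H^{-10}}\le\lambda^{-c}\kappa .$$

We propagate to $t_{q-1}$ with Lemma 3.3.

- The error above becomes $O(\mu^C\lambda^{-c}\kappa)$ in the energy norm.
- The error with $m>\Lambda$ is initially at most $1$, and it is multiplied by $Ce^{-\mu^K/8}\le\kappa$.
- The principal term changes by $O(\mu^{-4}\|G\|_{H^2})=O(\kappa)$.
- The nonlinear terms and $\partial(y-u)$ are $O(\kappa)$ by (3.16).

Thus $\|\nabla_ay\|+\|y_t-G\|\lesssim\kappa$ at time $t_{q-1}$.

The symbol $k_3\mathbb P(k)e_3$ is Lipschitz, and it equals $-\mu^{1/4}e_1+O(1)$ at $k_{q-1}$. Also $\|B_{q-1}\|_{C^1}\lesssim\mu^{1/b}$. So (2.2) gives
$$G=\tfrac12\kappa\mu^{1/4}W_{q-1}+O(\kappa\mu^{1/b})=\epsilon_{q-1}\big(W_{q-1}+O(\mu^{1/b-1/4})\big).$$
This proves (2.6) at level $q-1$, and with it Proposition 2.1. ∎

## 5 Uniqueness and Conservation of Energy

The notation of Sections 2–4 is not used here. Constants may depend on the solutions.

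### 5.1 The Pressure and the Lagrangian Equation

The following double regularity is known for the Euler equations [6]. We include the argument.

**Lemma 5.1.** *Let $\theta\le\frac12$. The pressure of a $C^\alpha$ solution lies in $C^\beta_{t,x}$ whenever $\beta<2\alpha$ and $\beta\le1$.*

*Proof.* The pressure is a signed sum of terms $\Delta^{-1}\operatorname{div}\operatorname{div}(V\otimes V)$, where $V$ is $v$ or a column of $F$. Each $V$ is divergence free. By (1.1), its spatial Littlewood–Paley pieces satisfy $|V_j|\lesssim2^{-j\alpha}$ and $|\nabla_{t,x}V_j|\lesssim2^{j(1-\alpha)}$.

The high-low terms can be written as $\Delta^{-1}\operatorname{div}(V_j\cdot\nabla V_{\le j-3})$. On the high-high terms, the Riesz transforms lose at most a factor $j$. So $p=\sum_{j\ge1} p_j$, with $|p_j|\lesssim j2^{-2j\alpha}$ and $|\nabla_{t,x}p_j|\lesssim j2^{j(1-2\alpha)}$. ∎

Let $\delta_hg=g(\cdot+h)-g$. For a family of coefficients $\kappa_h(t,a)$, define
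$$\mathcal D_\kappa(g,\varphi)=\int_{\mathbb R^3}\iint\kappa_h\,\delta_hg\cdot\delta_h\varphi\,da\,dt\,\frac{dh}{|h|^{3+2\theta}}.$$
The momentum equation can be tested with the $C^1$ function $\varphi\circ X^{-1}$. With $P=p\circ X$ and $\nabla=\nabla_a$, this gives
$$\Box X+\operatorname{div}(P\operatorname{cof}\nabla X)+\mathcal D_\kappa(X_t,\cdot)=0,\qquad\kappa_h=c_\theta\Big(\frac{|h|}{|\delta_hX|}\Big)^{3+2\theta}.\tag{5.1}$$
The $\kappa_h$ are bounded in $C^\alpha$ and bounded below, uniformly in $h$. When $\theta=0$, all terms involving $\mathcal D$ are omitted.

### 5.2 Proof of Theorem 1.4 (i)

Let $X,\tilde X$ be two solutions with the same data. After translating the labels, $y=X-\tilde X$ and $y_t$ vanish at $t=0$. By a continuation argument, it suffices to show that $y=0$ on some interval $[0,T_1]$.

**Step 1: the equation for the difference.** Set
$$\mathsf C=\int_0^1\operatorname{cof}\nabla(\tilde X+sy)\,ds.$$
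Its rows are divergence free. Since both determinants equal one, $\operatorname{div}(\mathsf C^Ty)=0$.

Extend $X$ and $\tilde X$ to small negative times by $X(-t)=2X(0)-X(t)$. Then compose them with a smooth periodic function of $t$ that has values in $[-T_1,3T_1]$ and equals $t$ on $[0,2T_1]$. For small $T_1$, this extends $\mathsf C$ and $\kappa_h$ periodically in time, with $\mathsf C^{-1}$ and $\kappa_h^{-1}$ bounded.

Let $\chi(t)$ be a cutoff equal to $1$ for $t\le T_1$ and to $0$ for $t\ge2T_1$. For large $\gamma$ put
$$u=e^{-\gamma t}\chi y,\qquad\pi=e^{-\gamma t}\chi(P-\tilde P),$$
extended by zero to $t<0$. In the Fourier variables $(\omega,k)\in\mathbb R\times\mathbb Z^3$, define
$$\tau=\gamma+i\omega,\qquad q=\tau^2+|k|^2,\qquad R=|\tau|+|k|,\qquad\rho^2=|q|+|\tau||k|^{2\theta}.$$
We use the space-time norms $\|u\|_+=\|\rho\hat u\|_{L^2}$ and $\|g\|_-=\|\rho^{-1}\hat g\|_{L^2}$.

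We have $\operatorname{Re}(q\bar\tau)=\gamma(|\tau|^2+|k|^2)$. Also $|q|\gtrsim R^2$ unless $|\tau|$ and $|k|$ are comparable. Hence
$$(\gamma+R^{2\theta})R\lesssim\rho^2\lesssim R^2.\tag{5.2}$$

Choose $\beta$ in Lemma 5.1 with $\beta>1-2\theta$ if $\theta>0$, and $\beta=1$ if $\theta=0$. Then $\mathcal Z=\|u\|_++\|\nabla\pi\|_-$ is finite. Subtracting the two equations (5.1) gives
$$qu+\mathcal D_\kappa(\tau u,\cdot)+\operatorname{div}(\pi\mathsf C)=r,\qquad\operatorname{div}(\mathsf C^Tu)=0.\tag{5.3}$$

**Step 2: the remainder.** We claim that, as $\gamma\to\infty$,
$$\|r\|_-\le o(1)\|u\|_++Ce^{-\gamma T_1}.\tag{5.4}$$
The terms with derivatives of $\chi$ give the exponential. There are two other kinds of terms.

The first is $e^{-\gamma t}\chi\,\mathcal D_{\kappa-\tilde\kappa}(\tilde X_t,\cdot)$. We have $|\kappa_h-\tilde\kappa_h|\lesssim|\delta_hy|/|h|$ and $|\delta_h\tilde X_t|\lesssim|h|^\alpha$. So its pairing with $\varphi$ is at most
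$$C\|u\|_{L^2H^s}\|\varphi\|_{L^2H^s},\qquad s=\tfrac12+\theta-\tfrac\alpha2 .$$

The second kind comes from $P(\operatorname{cof}\nabla X-\mathsf C)$ and $\tilde P(\mathsf C-\operatorname{cof}\nabla\tilde X)$. Since the cofactor matrix is quadratic, the pairing with $\varphi$ is a sum of integrals
$$\iint P^*\det(\nabla X^*_i,\nabla u_j,\nabla\varphi_l),\qquad P^*\in\{P,\tilde P\},\quad X^*\in\{X,\tilde X\}.$$
The bi-Lipschitz change of variables $x=X^*$ turns each into a component of $\iint P^*\,\nabla g\times\nabla g'$.

For spatial dyadic pieces $g_j,g'_l$ with $j\ge l$, only $P^*_{\le j+3}$ contributes. Moving the derivative from $g_j$ onto the pressure gives the bound $2^{j(1-\beta)+l}\|g_j\|\|g'_l\|$. By symmetry and Schur's test, we get the same estimate as before with $s=1-\beta/2$.

In both cases $s<\frac12+\theta$ or $s=\frac12$. So (5.2) gives (5.4).

**Step 3: smoothing the coefficients.** Let $\mathsf C_j$ be the space-time Littlewood–Paley pieces of $\mathsf C$. We claim that, uniformly in $\gamma$,
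$$\operatorname{div}(\mathsf C_j^T\varphi)=\operatorname{div}g_j,\qquad\|g_j\|_+\lesssim j\,2^{-j(\alpha-\frac12+\theta)}\|\varphi\|_+.\tag{5.5}$$
Split $\varphi=\varphi^{\rm lo}+\varphi^{\rm hi}$ at the space-time frequency $2^{j+4}$.

On the spectrum of $\varphi^{\rm hi}$, a shift of size at most $2^{j+1}$ changes $\rho^2$ by $O(2^jR)$. By (5.2), it changes $\rho$ by a factor of at most $C2^{j(1/2-\theta)}$ in either direction. Decompose $\varphi^{\rm hi}$ according to the dyadic size of $\rho$. After multiplication by $\mathsf C_j^T$, the spectra of the pieces overlap $O(j)$ times. Since $|\mathsf C_j|\lesssim2^{-j\alpha}$, the field $\mathsf C_j^T\varphi^{\rm hi}$ obeys the bound in (5.5).

For $\varphi^{\rm lo}$ we use the identity
$$\partial_t(\nabla g\times\nabla g')=\operatorname{curl}(g_t\nabla g'-g'_t\nabla g).$$
It shows that each row $\mathbf c$ of $\mathsf C$ satisfies $\partial_t\mathbf c=\operatorname{curl}\mathbf b$ with $\mathbf b\in C^\alpha$. Therefore $\mathbf c_j=\operatorname{curl}\Psi_j$, where
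$$\Psi_j=(\partial_t^2+\Delta)^{-1}(\partial_t\mathbf b_j-\operatorname{curl}\mathbf c_j)=O(2^{-j(1+\alpha)}).$$
For each component of $\varphi^{\rm lo}$, we have $\mathbf c_j\cdot\nabla\varphi^{\rm lo}=\operatorname{div}(\Psi_j\times\nabla\varphi^{\rm lo})$. By (5.2),
$$\|\Psi_j\times\nabla\varphi^{\rm lo}\|_+\lesssim(\gamma+2^j)2^{-j(1+\alpha)}\|\nabla\varphi^{\rm lo}\|\lesssim2^{-j(\alpha-\frac12+\theta)}\|\varphi\|_+.$$
This proves (5.5). By duality, $\|\operatorname{div}(\pi\mathsf C_j)\|_-$ obeys the same bound with $\|\nabla\pi\|_-$ on the right.

For $\theta>0$, choose $\frac12-\theta<\sigma<\alpha'<\alpha$ with $\sigma<\frac12+\theta$. Functions in $C^{\alpha'}$ are multipliers on $H^\sigma_{t,a}$. So the Cauchy–Schwarz inequality in $h$ gives
$$\begin{aligned}
|\mathcal D_\kappa(u_t,\varphi)|&\lesssim\sup_h\|\kappa_h\|_{C^{\alpha'}}\int\|\delta_hu\|_{H^{1-\sigma}_{t,a}}\|\delta_h\varphi\|_{H^\sigma_{t,a}}\frac{dh}{|h|^{3+2\theta}}\\
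&\lesssim\sup_h\|\kappa_h\|_{C^{\alpha'}}\|u\|_{H^{1/2+\theta}_{t,a}}\|\varphi\|_{H^{1/2+\theta}_{t,a}}.
\end{aligned}$$
By (5.2), both this term and $|\mathcal D_\kappa(\gamma u,\varphi)|$ are at most $C\sup_h\|\kappa_h\|_{C^{\alpha'}}\|u\|_+\|\varphi\|_+$.

We may now replace $\mathsf C,\kappa_h$ in (5.3) by their smooth frequency truncations $\mathsf C^J,\kappa_h^J$ at $2^J$. These are trigonometric polynomials. With $\mathcal Au=qu+\mathcal D_{\kappa^J}(\tau u,\cdot)$, we obtain
$$\begin{gathered}
\mathcal Au+\mathsf C^J\nabla\pi=r',\qquad\operatorname{div}\big((\mathsf C^J)^Tu\big)=\operatorname{div}g,\\
\|r'\|_-+\|g\|_+\le(\varepsilon_J+o(1))\mathcal Z+Ce^{-\gamma T_1},
\end{gathered}\tag{5.6}$$
where $\varepsilon_J\to0$ as $J\to\infty$.

**Step 4: the estimate for smooth coefficients.** Fix a large $J$ and let $\gamma\to\infty$. A fixed frequency shift changes each of $\tau,q,\rho$ by a factor $1+o(1)$, uniformly. So $\mathsf C^J$ and $\kappa_h^J$ commute, up to relative errors $o(1)$, with $\rho^{\pm1}$, $|\tau|^{\pm1/2}$, $\tau/|\tau|$ and $q/|q|$. All constants below are therefore independent of $J$.

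First, the equation in (5.6) and the invertibility of $\mathsf C^J$ give
$$\|\nabla\pi\|_-\lesssim\|u\|_++\|r'\|_-.$$

Next put $\mathsf d=\||\tau|^{1/2}|k|^\theta\hat u\|$. Using $\kappa_h^J\ge c$ and $\operatorname{Re}(q\bar\tau)\ge\gamma|\tau|^2$, we get
$$\begin{aligned}
\operatorname{Re}\langle\mathcal Au,\tfrac{\tau}{|\tau|}u\rangle&\ge c\,\mathsf d^2-o(1)\|u\|_+^2,\\
\operatorname{Re}\langle\mathcal Au,\tfrac q{|q|}u\rangle&\ge\||q|^{1/2}\hat u\|^2-C\mathsf d^2-o(1)\|u\|_+^2 .
\end{aligned}$$
So for a large constant $C'$, the multiplier $M=C'\tau/|\tau|+q/|q|$ satisfies $\operatorname{Re}\langle\mathcal Au,Mu\rangle\gtrsim\|u\|_+^2$.

The constraint in (5.6) gives
$$\langle\mathsf C^J\nabla\pi,Mu\rangle=\langle\nabla\pi,Mg\rangle+o(1)\mathcal Z^2.$$
Pairing the equation with $Mu$ now yields $\mathcal Z\lesssim\|r'\|_-+\|g\|_+$.

Choose $J$ so large that $\varepsilon_J\mathcal Z$ can be absorbed. Then $\|e^{-\gamma t}\chi y\|_{L^2_{t,a}}\lesssim e^{-\gamma T_1}$ for all large $\gamma$. Letting $\gamma\to\infty$ gives $y=0$ on $[0,T_1]$. ∎

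### 5.3 Proof of Theorem 1.4 (ii)

Since $\alpha>\frac14$, we can choose $\beta$ in Lemma 5.1 with $2\alpha+\beta>1$. Let a subscript $\ell$ denote mollification in $(t,a)$ at scale $\ell$, and let $\chi\in C_c^\infty(0,T)$. From (5.1),
$$-\tfrac12\iint\chi'\,|\partial X_\ell|^2=\iint\chi\,(P\operatorname{cof}\nabla X)_\ell:\nabla\partial_tX_\ell .$$
The commutator estimate of [7] gives
$$(P\operatorname{cof}\nabla X)_\ell=P_\ell\operatorname{cof}\nabla X_\ell+P_\ell\mathsf R+O(\ell^{\alpha+\beta}).$$
Here $\mathsf R=(\operatorname{cof}\nabla X)_\ell-\operatorname{cof}\nabla X_\ell$ is $O(\ell^{2\alpha})$ and has divergence-free rows. Likewise $\det\nabla X_\ell-1=O(\ell^{2\alpha})$.

Since $|\nabla\partial_tX_\ell|\lesssim\ell^{\alpha-1}$, integration by parts turns the right side of the energy identity into
$$-\iint\partial_t(\chi P_\ell)\,(\det\nabla X_\ell-1)-\iint\chi\,\partial_tX_\ell\cdot\mathsf R\nabla P_\ell+O(\ell^{2\alpha+\beta-1}).$$
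As $|\partial P_\ell|\lesssim\ell^{\beta-1}$, the whole expression is $O(\ell^{2\alpha+\beta-1})$ and tends to zero. Hence $\|\partial X\|^2=\|v\|^2+\|F\|^2$ is constant. ∎

## References

[1] D. Albritton, E. Brué, M. Colombo, Non-uniqueness of Leray solutions of the forced Navier–Stokes equations, *Ann. of Math.* 196 (2022).

[2] L. Andersson, L. Kapitanski, Cauchy problem for incompressible neo-Hookean materials, arXiv:2111.03955.

[3] K. Chen, J. Liu, Weak solutions of the three-dimensional hypoviscous elastodynamics with finite kinetic energy, arXiv:2104.11872.

[4] M. P. Coiculescu, S. Palasek, Non-uniqueness of smooth solutions of the Navier–Stokes equations from critical data, arXiv:2503.14699.

[5] F. Colombini, E. Jannelli, S. Spagnolo, Non-uniqueness in hyperbolic Cauchy problems, *Ann. of Math.* 126 (1987).

[6] M. Colombo, L. De Rosa, Regularity in time of Hölder solutions of Euler and hypodissipative Navier–Stokes equations, *SIAM J. Math. Anal.* 52 (2020).

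[7] P. Constantin, W. E, E. S. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, *Comm. Math. Phys.* 165 (1994).

[8] M. Dai, Instantaneous blowup and non-uniqueness of smooth solutions of MHD, arXiv:2604.08684.

[9] D. G. Ebin, Global solutions of the equations of elastodynamics of incompressible neo-Hookean materials, *Proc. Natl. Acad. Sci. USA* 90 (1993).

[10] M. Giardi, L. Székelyhidi Jr., $C^{1/5^-}$ convex integration solutions of ideal MHD, arXiv:2604.12091.

[11] P. Gwiazda, M. Michálek, A. Świerczewska-Gwiazda, A note on weak solutions of conservation laws and energy/entropy conservation, arXiv:1706.10154.

[12] T. Y. Hou, X. Qin, P. Song, W. Zhang, A viscous cascade construction of nonunique Leray–Hopf solutions to the unforced 3D Navier–Stokes equations, arXiv:2611.06117.

[13] X. Hu, H. Wu, Long-time behavior and weak-strong uniqueness for incompressible viscoelastic flows, arXiv:1411.0518.

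[14] Z. Lei, Global well-posedness of incompressible elastodynamics in two dimensions, arXiv:1402.6605.

[15] H. Li, P. Qu, Z. Zeng, M. Zhang, Sharp non-uniqueness for the hyper-viscous compressible 3D Oldroyd-type models: beyond the Lions exponent, arXiv:2609.15073.

[16] F.-H. Lin, C. Liu, P. Zhang, On hydrodynamics of viscoelastic fluids, *Comm. Pure Appl. Math.* 58 (2005).

[17] S. Mao, P. Qu, The null condition in elastodynamics leads to non-uniqueness, arXiv:2502.07521.

[18] S. Klainerman, M. Machedon, Smoothing estimates for null forms and applications, *Duke Math. J.* 81 (1995).

[19] T. C. Sideris, B. Thomases, Global existence for three-dimensional incompressible isotropic elastodynamics, *Comm. Pure Appl. Math.* 60 (2007).

[20] M. Vishik, Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II, preprints (2018).

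[21] H. Zhang, Local well-posedness for incompressible neo-Hookean elastic equations in almost critical Sobolev spaces, arXiv:2308.07739.

[22] Z. Zhang, Y. Zhou, Global well-posedness for incompressible Hookean elastodynamics in the critical Besov spaces, arXiv:2407.19238.
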